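\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Scal}{\mathcal S}
\newcommand{\op}{{\scriptscriptstyle(\mathrm{op})}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ii}{\mathrm i}
\newcommand{\vep}{\varepsilon}

\title{Convergence of critical oriented percolation to\\
infinite canonical super-Brownian motion on path space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the incipient infinite cluster of sufficiently spread-out
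oriented percolation above $4+1$ dimensions converges weakly, in the Skorokhod
space of measure-valued paths, to infinite canonical super-Brownian motion.
We prove the corresponding statement for the critical cluster and the canonical
measure. Previously, these processes were known to converge only in the sense
of finite-dimensional distributions. The proof uses three estimates on the
two-point function, and needs no further expansion and no small parameter.
It therefore also applies to spread-out long-range oriented percolation above
its upper critical dimension. There we obtain the asymptotics of the survival
probability, the existence of the incipient infinite cluster, and convergence
on path space to super-processes with stable motion.
\end{abstract}

\section{Introduction}

A critical branching object on $\Z^d$ should resemble super-Brownian motion
(SBM) on large scales when the dimension is high enough. If the object is
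conditioned to live forever, then the expected limit is \emph{infinite canonical
super-Brownian motion} (ICSBM), introduced by van der Hofstad \cite{H06}. The
principal example in \cite{H06} is the incipient infinite cluster (IIC) of
spread-out oriented percolation in dimensions $d>4$. Building on
\cite{HHS02,HS03}, it is shown there that the moment measures of the IIC, and
hence its finite-dimensional distributions, converge to those of ICSBM.
Tightness is left as an open problem.

Much has been learned about this model since. The asymptotics of the survival
probability were found in \cite{HHS07}, with a shorter proof in \cite{HH13}.
Together with \cite{HP07}, they give convergence of the finite-dimensional
distributions of the cluster conditioned to survive. Holmes and Perkins
\cite{HP20} proved convergence of its range. Convergence on path space is known
for the voter model \cite{CDP00} and for lattice trees \cite{HHP17}. For
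oriented percolation it has, as far as we know, remained open since
\cite{HS03}.

The obstacle is that the number of particles is not a martingale. Particles
that are close together compete for the same sites, so the future of a
generation depends on its microscopic arrangement. Tightness requires us to
exclude even a single generation that is arranged in an atypical way.

Our first aim is to prove tightness, both for the IIC and for the critical
cluster. Our second aim is to show that the whole scaling limit follows from
properties of the two-point function. In particular, we do not use the lace
expansions for the higher-point functions, for the IIC or for the survival
probability. This allows us to treat the long-range models of Chen and Sakai
\cite{CS08,CS09}, for which we know of no earlier super-process limit in any
sense.

The paper has four parts. Section~\ref{sec-res} contains the results. In
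Section~\ref{sec-le}, we show that a large cluster is in \emph{local
equilibrium}: a sum over the particles of an almost local quantity is close to
a constant times the number of particles. In Section~\ref{sec-mom}, we deduce
the convergence of the $r$-point functions and construct the IIC. In
Section~\ref{sec-path}, we prove tightness by comparing two time scales. Any
configuration of order $n$ particles reaches local equilibrium within
$cn/\log n$ steps. For small $c$, the chance of a fluctuation of order $n$
during that time is so small that we can sum it over all generations.

\section{The scaling limit of oriented percolation}
\label{sec-res}

\subsection{Model and main results}

Let $D$ be a probability distribution on $\Z^d$ with $D(x)=D(-x)$. Let $p>0$,
put $q=pD$, and suppose that $\sup_xq(x)<1$. The directed bonds
$((x,n),(y,n+1))$ of $\Z^d\times\Z_+$ are occupied independently, with
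probabilities $q(y-x)$. We write $\Pb$ for their law, and $\Fcal_n$ for the
$\sigma$-algebra generated by the bonds up to time $n$. For finite
$U\subset\Z^d$, let $\xi^U_n$ be the set of $x$ such that an occupied path leads
from $U\times\{0\}$ to $(x,n)$. We abbreviate $\xi_n=\xi_n^{\{0\}}$, and set
\[
\tau_n(x)=\Pb(x\in\xi_n),\quad
\hat\tau_n(k)=\sum_xe^{\ii k\cdot x}\tau_n(x),\quad
\bar\tau_n=\hat\tau_n(0),\quad
\theta_n=\Pb(\xi_n\ne\varnothing).
\]
In all applications $p=p_c$. Criticality and high dimension enter only through
the following assumption on the two-point function.

\medskip\noindent
\textbf{Assumption T.} There are $K\ge1$, $\alpha\in(0,2]$, $c_0>0$ and a
positive sequence $(a_n)$, regularly varying of index $1/\alpha$, such that
\begin{itemize}
\item[(T1)] $K^{-1}\le\bar\tau_n\le K$ for all $n\ge0$;
\item[(T2)] $b_n:=\sum_x\tau_n(x)^2\le K(n\log n)^{-2}$ for all $n\ge2$;
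\item[(T3)] $\hat\tau_n(k/a_n)/\bar\tau_n\to e^{-\psi(k)}$ for all $k\in\R^d$,
where $\psi(k)=c_0|k|^\alpha$.
\end{itemize}

We next describe the limits. Let $\mathcal M$ be the space of finite measures on
$\R^d$ with the weak topology, and let $\mathcal D$ be the Skorokhod space of
c\`adl\`ag paths from $[0,\infty)$ to $\mathcal M$. We write $\mu(f)=\int f\,d\mu$
and $f_k(x)=e^{\ii k\cdot x}$. Let $\N_0$ be the canonical measure of the
super-process with unit branching rate whose motion is the L\'evy process with
exponent $\psi$. For $\alpha=2$, this is SBM. We use the following standard
facts \cite[Sections II.5 and II.7]{Per02}.
\begin{itemize}
\item[(S1)] For the super-process started from $\vep\delta_0$, the process
$s\mapsto e^{-(t-s)_+\psi(k)}X_{s\wedge t}(f_k)$ is a continuous martingale with
moments of all orders. The bracket of the martingales for $(t,k)$ and $(t',k')$
has density $e^{-(t-s)\psi(k)-(t'-s)\psi(k')}X_s(f_{k+k'})$ on $[0,t\wedge t']$.
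\item[(S2)] At positive times, this super-process is the sum of the points of a
Poisson process with intensity $\vep\N_0$.
\item[(S3)] Under $\N_0$, the path is continuous, starts from the zero measure,
and is Markov at positive times with the transitions of the super-process.
Also, $\N_0(X_t(1)\in dx)=(2/t)^2e^{-2x/t}dx$ for $x>0$.
\end{itemize}
The Fourier transforms of the moment measures are
\[
\hat M^{(r)}_{\vec t}(\vec k)=\N_0\Big(\prod_{i=1}^rX_{t_i}(f_{k_i})\Big).
\]
Let $\Pb_t$ be the probability measure with density $X_t(1)$ with respect to
$\N_0$. As in \cite{H06}, the \emph{infinite canonical measure} $\Pb_\infty$ is
the law that agrees with $\Pb_t$ on $\sigma(X_s:s\le t)$ for every $t>0$. For
$\psi(k)=|k|^2/2d$, it is ICSBM.

The two approximations of the IIC are
\[
\Pb^\op_n(E)=\frac{\Eb[\,|\xi_n|;E\,]}{\bar\tau_n},\qquad
\Qb^\op_n(E)=\Pb(E\mid\xi_n\ne\varnothing).
\]

\begin{theorem}\label{thm-iic}
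Under Assumption T, there are $A,V\in(0,\infty)$ such that
\[
\bar\tau_n\to A,\qquad n\theta_n\to\frac2{AV}.
\]
Moreover, there is a probability measure $\Pb^\op_\infty$, under which the
cluster of the origin is a.s.\ infinite, such that $\Pb^\op_n(E)$ and
$\Qb^\op_n(E)$ converge to $\Pb^\op_\infty(E)$ for all $m$ and $E\in\Fcal_m$.
\end{theorem}

With these constants, we define the rescaled cluster by
\[
X^n_t=\frac1{A^2Vn}\sum_{x\in\xi_{\lfloor nt\rfloor}}\delta_{x/a_n}.
\]
The following theorem is our main result.

\begin{theorem}\label{thm-main}
Suppose that Assumption T holds.
\begin{itemize}
\item[(a)] Under $\Pb^\op_\infty$, the law of $X^n$ converges weakly on
$\mathcal D$ to $\Pb_\infty$.
\item[(b)] For every $t>0$, under $\Qb^\op_{\lfloor nt\rfloor}$, the law of $X^n$
converges weakly on $\mathcal D$ to $\N_0(\,\cdot\mid X_t(1)>0)$.
\item[(c)] For all $r\ge1$, $t_i>0$ and $k_i\in\R^d$,
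\[
AVn\,\Eb\prod_{i=1}^rX^n_{t_i}(f_{k_i})\to\hat M^{(r)}_{\vec t}(\vec k),\qquad
\Eb^\op_\infty\prod_{i=1}^rX^n_{t_i}(f_{k_i})\to
\Eb_\infty\prod_{i=1}^rX_{t_i}(f_{k_i}).
\]
\end{itemize}
\end{theorem}

One consequence, which finite-dimensional convergence does not give, is the
exact tail of the size of the largest generation.

\begin{cor}\label{cor-width}
Under Assumption T, $\Pb(\max_{j\ge0}|\xi_j|>n)\sim A/n$ as $n\to\infty$.
\end{cor}

\subsection{Models that satisfy the assumption}

The \emph{spread-out model} is the one studied in \cite{H06,HHS02,HS03}. Its
step distribution satisfies Assumption D of \cite{HS02} with parameter $L$. An
example is the uniform distribution on $\{0<\|x\|_\infty\le L\}$.

The \emph{long-range model} with index $\alpha_0>0$ is the one studied in
\cite{CS08,CS09}. Here $D(x)$ is proportional to $\varphi(x/L)$, where $\varphi$
is a bounded, piecewise continuous probability density with the symmetries of
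the lattice, and $\varphi(x)\asymp|x|^{-d-\alpha_0}$ for large $x$. As in those
papers, we assume that $1-\hat D(k)$ is asymptotic, as $k\to0$, to a positive
multiple of $|k|^{\alpha_0\wedge2}$, or of $|k|^2\log(1/|k|)$ if $\alpha_0=2$.

\begin{theorem}\label{thm-models}
Let $p=p_c$ and let $L$ be sufficiently large. Then Assumption T, and with it
each of the above results, holds for
\begin{itemize}
\item[(i)] the spread-out model with $d>4$, where $a_n=\sqrt{v\sigma^2n}$ is the
scaling in \cite{H06} and $\psi(k)=|k|^2/2d$;
\item[(ii)] the long-range model with $d>2\alpha$, where $\alpha=\alpha_0\wedge2$,
and $a_n=n^{1/\alpha}$ if $\alpha_0\ne2$, while $a_n=\sqrt{n\log(n+1)}$ if
$\alpha_0=2$.
\end{itemize}
\end{theorem}

For (ii), we first turn an infrared bound into a bound at a fixed time. Here
and below, $C$ denotes a finite constant that may change from line to line.

\begin{lemma}\label{lem-ir}
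Let $G_p(k,z)=\sum_n\hat\tau_n(k)z^n$, computed at parameter $p$. Suppose that
$D^{*2n}(0)\le Cn^{-\nu}$ for some $\nu>0$, and that
\begin{equation}\label{e-ir}
|G_p(k,z)|\le\frac C{|1-z\hat D(k)|}\qquad(p<p_c,\ |z|=1,\ k\in[-\pi,\pi]^d).
\end{equation}
Then $\sup_x\tau_n(x)\le Cn^{-\nu}$ at $p=p_c$.
\end{lemma}

\begin{proof}
Let $p<p_c$. The maximum principle for $(1-z\hat D(k))G_p(k,z)$ extends
\eqref{e-ir} to $|z|\le1$. Fix an integer $r>\nu+1$. By the Markov property and
a union bound, $\tau_n\le\tau_{n_1}*\dots*\tau_{n_r}$ whenever
$n_1+\dots+n_r=n$. We sum over the $\binom{n+r-1}{r-1}$ choices of the $n_i$, and
use Fourier inversion and Cauchy's formula on $|z|=1-1/n$, where $n\ge2$. On
this circle, $|1-z\hat D(k)|$ is at least each of $1/n$, $1-|\hat D(k)|$ and
$|\sin\arg z|$. Integration over $\arg z$ therefore gives
\[
n^{r-1}\tau_n(x)\le C\int_{[-\pi,\pi]^d}\big(n^{-1}+1-|\hat D(k)|\big)^{1-r}dk.
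\]
Since $\int\hat D(k)^{2m}dk\le Cm^{-\nu}$, the set $\{1-|\hat D|\le s\}$ has
volume at most $Cs^\nu$. Summation over $s=2^l/n$ bounds the integral by
$Cn^{r-1-\nu}$. The constants do not depend on $p$, so we can let
$p\uparrow p_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-models}]
In both models $p_c\to1$ and $\|D\|_\infty\to0$ as $L\to\infty$, so that
$\sup q<1$. Note also that $b_n\le\bar\tau_n\sup_x\tau_n(x)$.

For (i), \cite[Theorem 1.1]{HS03} gives
$\hat\tau_n(k/\sqrt{v\sigma^2n})\to Ae^{-|k|^2/2d}$ with $A\in(0,\infty)$, and
$\sup_x\tau_n(x)\le Cn^{-d/2}$. These imply (T1)--(T3).

For (ii), \cite[Theorem 1.5(i)]{CS08} states that $\bar\tau_n$ has a positive
finite limit, and \cite[Theorem 1.1]{CS09} is (T3). By
\cite[Proposition 1.1 and Theorem 1.2]{CS08}, we have
$\|D^{*n}\|_\infty\le Cn^{-d/\alpha}$, and
$|G_p(k,z)|\le C/(|\arg z|+1-\hat D(k))$ for $p<p_c$ and $|z|=1$. The latter
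implies \eqref{e-ir}. Lemma~\ref{lem-ir} with $\nu=d/\alpha>2$ gives (T2).
\end{proof}

\subsection{Discussion and notes}

For the spread-out model, Theorem~\ref{thm-iic} and Theorem~\ref{thm-main}(c)
are known \cite{H06,HHS02,HHS07,HS03}. Comparison of the first two moments shows
that our $A$ and $V$ are the constants in those papers. For this model, the new
statements are Theorem~\ref{thm-main}(a,b) and Corollary~\ref{cor-width}. The
expansions give power-law error terms for the moments, whereas our method gives
no rates.

Nguyen and Yang \cite{NY93,NY95} state (T1), (T3) and an infrared bound for the
nearest-neighbour model in sufficiently high dimensions. By
Lemma~\ref{lem-ir}, these statements imply Assumption T, and our proofs allow
periodic $D$. We have kept this model out of Theorem~\ref{thm-models} because
Chen, Handa and Kamijima \cite{CHK} point out a difficulty in \cite{NY93} at the
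points where $\hat D=-1$. They resolve it on the body-centred cubic lattice.

For high-dimensional \emph{unoriented} percolation, super-Brownian limits have
recently been obtained in \cite{BH26,CCFK26,CCHS26}, and long-range models are
treated in \cite{Hut25}. The idea of reaching the IIC and the higher-point
functions from two-point estimates, without a new expansion, is present in this
line of work; see also \cite{CCHS25}. There the cluster is viewed as a measure,
a set or a metric measure space. Convergence of that kind does not control the
size of every generation, which is the issue here.

\section{Local equilibrium}
\label{sec-le}

Assumption T is in force from now on. Let $S$ be the support of $D$, let
$\Lambda$ be the group generated by $S+S$, and put
$B_R=\{x\in\Lambda:|x|\le R\}$. Let $\Scal$ be the countable collection of finite
subsets of $\Z^d$ that lie in a single coset of $\Lambda$. Then $(\xi^U_n)$ is a
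Markov chain on $\Scal$, and $\xi_n^{U\cup W}=\xi^U_n\cup\xi^W_n$. All sets of
particles below belong to $\Scal$. For $u:\Scal\to\mathbb C$, we write
\[
Pu(U)=\Eb u(\xi^U_1),\qquad
\nabla_xu(U)=u(U\cup\{x\})-u(U\setminus\{x\}),
\]
and $\Lip(u)=\sup|\nabla_xu(U)|$, the supremum being over
$U\cup\{x\}\in\Scal$. By (T1), $\Lip(P^nu)\le K\Lip(u)$. The main examples are
\[
e_\omega(U)=\sum_{x\in U}e^{\ii\omega\cdot x},\qquad
F_n(U)=P^ne_0(U)=\Eb|\xi^U_n|.
\]

\subsection{Fluctuations and pair correlations}

Different sites use different incoming bonds. Therefore the events
$\{y\in\xi^U_1\}$ are independent, with probabilities
$\pi_y(U)=1-\prod_{x\in U}(1-q(y-x))$. These satisfy
\begin{equation}\label{e-pi}
\sum_y\pi_y(U)\le p|U|,\qquad 1-\pi_y(U)\ge\kappa:=\prod_x(1-q(x))>0.
\end{equation}
Let $\Gamma(u,v)=P(uv)-(Pu)(Pv)$ be the covariance in one step.

\begin{lemma}\label{lem-step}
Let $\Lip(u),\Lip(v)\le\ell$, let $\eta=\xi^U_1$, and write $\pi_y=\pi_y(U)$. If
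$u$ is real and $|s|\le1/\ell$, then
\begin{equation}\label{e-exp}
\Eb e^{s(u(\eta)-Pu(U))}\le e^{s^2\ell^2p|U|}.
\end{equation}
Let $\eta^y$ be obtained from $\eta$ by independently resampling all sites that
follow $y$ in lexicographic order. Then, for complex $u$ and $v$,
\begin{equation}\label{e-cov}
\Gamma(u,v)(U)=\sum_y\pi_y(1-\pi_y)\,
\Eb\big[\nabla_yu(\eta)\,\nabla_yv(\eta^y)\big].
\end{equation}
\end{lemma}

\begin{proof}
Since $|\eta|$ has all exponential moments, it suffices by dominated convergence
to treat the intersection of $\eta$ with a finite box. Reveal the sites in
lexicographic order. The increment at $y$ of the Doob martingale of $u(\eta)$ is
\[
\Delta_y=(I[y\in\eta]-\pi_y)\,\Eb[\nabla_yu(\eta)\mid\text{sites before }y].
\]
As $e^x\le1+x+x^2$ for $|x|\le1$, the conditional mean of $e^{s\Delta_y}$ is at
most $e^{s^2\ell^2\pi_y}$. This gives \eqref{e-exp}. Orthogonality of the
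increments gives \eqref{e-cov}.
\end{proof}

Taking $s=\pm1/(\ell\sqrt{|U|})$ in \eqref{e-exp}, for the real and imaginary
parts of $u$, we obtain
\begin{equation}\label{e-inc}
\Eb|u(\xi^U_1)-Pu(U)|^r\le C_r\Lip(u)^r|U|^{r/2}\qquad(r\ge1).
\end{equation}
Consider the martingale $M_j=P^{N-j}u(\xi^U_j)$. For $r\ge2$ and $i<j\le N$, the
inequalities of Burkholder and Minkowski give
\begin{equation}\label{e-burk}
\Eb|M_j-M_i|^r\le C_r\Lip(u)^r(j-i)^{r/2}\max_{l<j}\Eb|\xi^U_l|^{r/2}.
\end{equation}
We apply this with $u=e_0$. Induction over $s=1,2,4,\dots$, followed by
H\"older interpolation, yields
\begin{equation}\label{e-mom}
\max_{j\le n}\Eb|\xi^U_j|^s\le C_{s,U}\,n^{s-1}\qquad(n\ge1,\ s\in[1,\infty)).
\end{equation}
We also note that $\theta_n\to0$. Indeed,
$\kappa^R\,\Pb(1\le|\xi_n|\le R)\le\theta_n-\theta_{n+1}\to0$, while
$\Pb(|\xi_n|>R)\le K/R$.

The interaction between particles will be measured by
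\[
g=\sum_{n\ge0}\tau_n*\tau_n,\qquad
\rho^U_n(z)=I[z\ne0]\sum_x\Pb(x,x+z\in\xi^U_n).
\]

\begin{lemma}\label{lem-pair}
We have $g\in\ell^2(\Z^d)$. For all $n$, $U$ and $x\ne x'$,
\begin{align}
\Eb\big|\xi^{\{x\}}_n\cap\xi^{\{x'\}}_n\big|&\le Kg(x-x'),\label{e-meet}\\
\|\rho^U_n\|_2&\le K\|g\|_2|U|+K\sqrt{b_n}\,|U|^2.\label{e-rho}
\end{align}
\end{lemma}

\begin{proof}
By symmetry, Young's inequality and (T2),
\[
\|g\|_2^2=\sum_{m,n}\|\tau_m*\tau_n\|_2^2\le K^2\sum_n(2n+1)b_n<\infty.
\]
If paths from $x$ and $x'$ reach the same site at time $n$, we cut them at their
first common vertex $(y,j)$. The BK inequality bounds the left side of
\eqref{e-meet} by $\sum_{j\le n}\sum_y\tau_j(y-x)\tau_j(y-x')\bar\tau_{n-j}$,
which is at most $Kg(x-x')$.

Paths from $U$ to two different sites at time $n$ either have a last common
vertex, or are vertex-disjoint. Hence, again by the BK inequality,
\[
\rho^U_n(z)\le K|U|g(z)+\sum_{x,x'\in U}(\tau_n*\tau_n)(z+x-x').
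\]
Since $\|\tau_n*\tau_n\|_2\le K\sqrt{b_n}$, this proves \eqref{e-rho}.
\end{proof}

\subsection{Regular functions}

We say that $u:\Scal\to\mathbb C$ has \emph{frequency} $\omega\in\R^d$ if
$u(\varnothing)=0$ and $u(U+x)=e^{\ii\omega\cdot x}u(U)$ for all $U\in\Scal$ and
$x\in\Z^d$. For such $u$, let
\[
\gamma_u(z)=\sup_{U\subset\Lambda}|\nabla_0\nabla_zu(U)|
\qquad(z\in\Lambda\setminus\{0\}),
\]
and $\gamma_u(z)=0$ otherwise. We write
$\|\gamma\|_{>R}=(\sum_{|z|>R}\gamma(z)^2)^{1/2}$. A family of functions, each
with a frequency, is called \emph{regular} if
\[
\sup_u\Lip(u)<\infty,\qquad\lim_{R\to\infty}\sup_u\|\gamma_u\|_{>R}=0.
\]
A function is regular if it forms a regular family by itself. The $e_\omega$
form a regular family, since $\Lip(e_\omega)=1$ and $\gamma_{e_\omega}=0$.

As $\gamma_u\le2\Lip(u)$, the norms $\|\gamma_u\|_2$ are bounded on a regular
family. As $|u(U)|\le\Lip(u)|U|$, every sequence in a regular family has a
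pointwise convergent subsequence. A family stays regular when we add its
pointwise limits. It also stays regular when we add linear combinations of
members with a common frequency, provided that the sum of the absolute values
of the coefficients is bounded.

Removing distant particles one at a time gives, for $R\ge0$,
\begin{equation}\label{e-loc}
\big|\nabla_xu(W)-\nabla_xu(W\cap(x+B_R))\big|
\le\sum_{y\in W:\,|y-x|>R}\gamma_u(y-x).
\end{equation}
For $R=0$, the second term on the left is $u(\{x\})$.

\begin{lemma}\label{lem-reg}
If $u$ is regular, then
\begin{equation}\label{e-gam}
\gamma_{P^nu}\le K\Lip(u)\,g+\tau_n*\tau_n*\gamma_u.
\end{equation}
If $\mathcal U$ is a regular family, then so is
$\{P^nu:u\in\mathcal U,\ n\ge0\}$.
\end{lemma}

\begin{proof}
Let $0,z\notin U$, and put $Z=\xi^U_n$, $X=\xi^{\{0\}}_n$, $Y=\xi^{\{z\}}_n$ and
$Y'=Y\setminus X$. Then
\[
\nabla_0\nabla_zP^nu(U)=\Eb\big[u(Z\cup X\cup Y')-u(Z\cup X)-u(Z\cup Y)+u(Z)\big].
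\]
Replacing $Y$ by $Y'$ in the third term costs at most
$\Lip(u)\Eb|X\cap Y|\le K\Lip(u)g(z)$. After this replacement, telescoping over
$X$ and over $Y'$ bounds the integrand by $\sum_{x\in X,y\in Y'}\gamma_u(y-x)$.
If $x\in X$ and $y\in Y'$, then the paths from $0$ to $x$ and from $z$ to $y$
are disjoint. By the BK inequality, this event has probability at most
$\tau_n(x)\tau_n(y-z)$. This proves \eqref{e-gam}.

The operator $P$ preserves frequencies. Split $\gamma_u$ at a radius $R'$ and
use $\tau_n*\tau_n\le g$ for the inner part. This gives
\[
\|\tau_n*\tau_n*\gamma_u\|_{>R}
\le2\Lip(u)\,\|g*\mathbf 1_{B_{R'}}\|_{>R}+K^2\|\gamma_u\|_{>R'}.
\]
The second claim follows by letting $R\to\infty$ and then $R'\to\infty$.
\end{proof}

The next lemma turns pointwise convergence into an estimate that is uniform in
time and in the initial configuration.

\begin{lemma}\label{lem-unif}
Let $(u_i)$ be a regular family with $u_i\to0$ pointwise. Then there are
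$\vep_i\to0$ such that, for all $n\ge0$ and $U\in\Scal$,
\[
\Eb|u_i(\xi^U_n)|\le\vep_i\big(|U|+\sqrt{b_n}\,|U|^2\big).
\]
\end{lemma}

\begin{proof}
Build up a set $W$ one particle at a time, and use \eqref{e-loc}, to get
\[
|u_i(W)|\le2|W|\max_{W'\subset B_R}|u_i(W')|
+\sum_{x,y\in W:\,|y-x|>R}\gamma_{u_i}(y-x).
\]
By the Cauchy--Schwarz inequality,
\[
\Eb|u_i(\xi^U_n)|\le2K|U|\max_{W'\subset B_R}|u_i(W')|
+\|\gamma_{u_i}\|_{>R}\,\|\rho^U_n\|_2.
\]
Now use \eqref{e-rho}, and let $R=R_i$ tend to infinity sufficiently slowly.
\end{proof}

\subsection{The harmonic function}

\begin{theorem}\label{thm-ratio}
The limit $h(U)=\lim_nF_n(U)$ exists for all $U\in\Scal$. The function $h$ is
increasing, is positive on non-empty sets, and satisfies $Ph=h$, $\Lip(h)\le K$
and $\gamma_h\le Kg$. For every regular $u$ with frequency $0$, there is a
constant $\langle u\rangle$ such that $P^nu\to\langle u\rangle h$ pointwise.
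\end{theorem}

In particular, $\langle e_0\rangle=\langle h\rangle=1$, and
$\bar\tau_n\to A:=h(\{0\})$. Before proving the theorem, we show that a positive
fraction of the particles is almost isolated, whatever the initial set. Let
$F_*(U)=\inf_nF_n(U)$. Since $F_{m+n}\le KF_m$, we have, for $U\ne\varnothing$,
\begin{equation}\label{e-Fstar}
K^{-1}\le F_*(U)\le\liminf_nF_n(U)\le\limsup_nF_n(U)\le KF_*(U).
\end{equation}
Define $I_\delta(W)=\{x\in W:\sum_{y\in W\setminus\{x\}}g(y-x)\le\delta\}$.

\begin{lemma}\label{lem-iso}
For every $\delta>0$, there is $c_\delta>0$ such that, for all $U\in\Scal$,
\[
\liminf_n\Eb|I_\delta(\xi^U_n)|\ge c_\delta F_*(U).
\]
\end{lemma}

\begin{proof}
By the Markov property at time $m$ and \eqref{e-rho},
\[
\|\rho^U_{m+n}\|_2\le K\|g\|_2F_m(U)+K\sqrt{b_n}\,\Eb|\xi^U_m|^2.
\]
Letting $n\to\infty$ and optimising over $m$, we find that
$\limsup_n\|\rho^U_n\|_2\le K\|g\|_2F_*(U)$.

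Choose $R$ with $K\|g\|_2\|g\|_{>R}\le\delta/2$. Call $x\in\xi^U_n$ \emph{good}
if $\sum_{y\in\xi^U_n:|y-x|>R}g(y-x)\le\delta$. The expected number of particles
that are not good is at most
$\delta^{-1}\|g\|_{>R}\|\rho^U_n\|_2\le F_*(U)/2+o(1)$. So the expected number of
good particles is at least $F_*(U)/2-o(1)$.

Given $\xi^U_{n-1}$, the event that $x$ is a good particle is independent of the
other sites of $x+B_R$. By \eqref{e-pi}, these are all empty with probability at
least $\kappa^{|B_R|}$, and in that case $x\in I_\delta(\xi^U_n)$. Thus we can
take $c_\delta=\kappa^{|B_R|}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ratio}]
For the moment, let $h$ be any subsequential pointwise limit of
$J^{-1}\sum_{n<J}F_n$. It is increasing, has frequency $0$, and $Ph=h$ by
dominated convergence. Also $\Lip(h)\le K$, $\gamma_h\le Kg$ by \eqref{e-gam},
and $F_*\le h\le KF_*$ by \eqref{e-Fstar}.

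We may assume that $u$ is real. By \eqref{e-Fstar}, the number
\[
\lambda=\sup_{U\ne\varnothing}\ \limsup_n\frac{P^nu(U)}{h(U)}
\]
satisfies $|\lambda|\le K\Lip(u)$. Put $w_n=\lambda h-P^nu=P^nw_0$ and
$w=\liminf_nw_n$. The $w_n$ form a regular family. By the definition of
$\lambda$ and Fatou's lemma,
\begin{equation}\label{e-w}
w\ge0,\qquad\inf_{U\ne\varnothing}\frac{w(U)}{h(U)}=0,\qquad
w\ge P^jw\quad(j\ge0).
\end{equation}
We prove that $w_n\to0$ in three steps.

\emph{Step 1: $w(\{0\})=0$.} Since
$\|\tau_n*\tau_n*\gamma_{w_0}\|_\infty\le K\sqrt{b_n}\|\gamma_{w_0}\|_2\to0$,
\eqref{e-gam} gives $\limsup_n\gamma_{w_n}\le C_1g$ pointwise, for some $C_1>0$.
Apply \eqref{e-loc} with $R=0$ to $w_n$, and take the lower limit. For $x\in W$,
this gives
\[
w(W)\ge w(W\setminus\{x\})+w(\{0\})-C_1\sum_{y\in W\setminus\{x\}}g(y-x).
\]
Suppose that $w(\{0\})>0$, and let $\delta=w(\{0\})/(2C_1)$. Removing the points
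of $I_\delta(W)$ one at a time, and using $w\ge0$, we get
$w(W)\ge\frac12w(\{0\})|I_\delta(W)|$. By \eqref{e-w} and Lemma~\ref{lem-iso},
\[
w(U)\ge\liminf_j\Eb w(\xi^U_j)\ge\frac{c_\delta\,w(\{0\})}{2K}\,h(U)
\qquad\text{for all }U.
\]
This contradicts the middle statement in \eqref{e-w}.

\emph{Step 2: a subsequence of $(w_n)$ tends to $0$ pointwise.} Choose
$n_i\to\infty$ with $w_{n_i}(\{0\})\to0$, and fix $j$. Then
$\Eb w_{n_i-2j}(\xi_{2j})\to0$. The negative parts of the variables
$w_{n_i-2j}(\xi_{2j})$ tend to $0$ because $w\ge0$, and they are dominated by
$C|\xi_{2j}|$. Hence $\Eb|w_{n_i-2j}(\xi_{2j})|\to0$.

Let $S_{2j}$ be the $2j$-fold sumset of $S$. For each finite non-empty
$U\subset S_{2j}$, we have $\Pb(\xi_{2j}=U)>0$. To see this, occupy one path to
each point of $U$, and make all other bonds that leave these paths vacant, which
is possible since $\kappa>0$. Thus $w_{n_i-2j}(U)\to0$ for all such $U$. The
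sets $S_{2j}$ increase to $\Lambda$, because $S$ is symmetric. A diagonal
argument and translation invariance now give $m_i\to\infty$ with $w_{m_i}\to0$
on $\Scal$.

\emph{Step 3: the whole sequence tends to $0$.} By Lemma~\ref{lem-unif},
\[
\sup_{j\ge0}|w_{m_i+j}(U)|\le\sup_{j\ge0}\Eb|w_{m_i}(\xi^U_j)|\to0.
\]
Therefore $P^nu\to\lambda h$. The case $u=e_0$ shows that $F_n$ converges, and
its limit must be the Ces\`aro limit $h$.
\end{proof}

\subsection{The motion and the law of large numbers}

We now allow small non-zero frequencies. We first extend (T3) to all finite
initial sets.

\begin{prop}\label{prop-motion}
If $m_n\to\infty$ and $m_n/n\to t\in[0,\infty)$, then
$P^{m_n}e_{k/a_n}\to e^{-t\psi(k)}h$ pointwise.
\end{prop}

\begin{proof}
Given any subsequence, pass to a further one along which $P^{m_n-j}e_{k/a_n}$
converges pointwise, to $v_j$ say, for every $j\ge0$. The $v_j$ form a regular
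family with frequency $0$, and $v_0=P^jv_j$ by dominated convergence. Choose
$j_l\to\infty$ such that $v_{j_l}$ converges pointwise to some $v$. Then
$P^{j_l}(v_{j_l}-v)\to0$ by Lemma~\ref{lem-unif}, and
$P^{j_l}v\to\langle v\rangle h$ by Theorem~\ref{thm-ratio}. So $v_0$ is a
multiple of $h$.

Characteristic functions converge locally uniformly in (T3), and
$a_{m_n}/a_n\to t^{1/\alpha}$ by regular variation. Therefore
$v_0(\{0\})=\lim\hat\tau_{m_n}(k/a_n)=Ae^{-t\psi(k)}$, which identifies the
multiple.
\end{proof}

\begin{prop}\label{prop-lln}
Let $(u_i)$ be a regular family with frequencies $\omega_i\to0$, and suppose
that $u_i\to u$ pointwise. Then, for every $U\in\Scal$ and $n_i\to\infty$,
\[
\Eb\big|u_i(\xi^U_{n_i})-\langle u\rangle e_{\omega_i}(\xi^U_{n_i})\big|\to0.
\]
\end{prop}

\begin{proof}
Put $w_i=u_i-\langle u\rangle e_{\omega_i}$ and $w=u-\langle u\rangle e_0$. For
fixed $m$, we have $P^mw_i\to P^mw$ pointwise, and $P^mw\to0$ as $m\to\infty$.
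We can therefore let $m_i\to\infty$ so slowly that $P^{m_i}w_i\to0$ pointwise,
$j_i:=n_i-m_i\ge0$ and $m_i\theta_{j_i}\to0$. By \eqref{e-burk} with $r=2$, the
variance of $w_i(\xi^U_{n_i})$ given $\Fcal_{j_i}$ is at most
$Cm_i|\xi^U_{j_i}|$. Hence
\[
\Eb|w_i(\xi^U_{n_i})|\le\Eb\big|P^{m_i}w_i(\xi^U_{j_i})\big|
+C\sqrt{m_i}\;\Eb\big[|\xi^U_{j_i}|^{1/2}\big].
\]
The first term tends to $0$ by Lemmas~\ref{lem-reg} and~\ref{lem-unif}. By the
Cauchy--Schwarz inequality, the second is at most $C|U|\sqrt{m_i\theta_{j_i}}$.
\end{proof}

\subsection{The branching rate}

\begin{prop}\label{prop-beta}
There is $\beta\in(0,\infty)$ with the following property. Let $(u_i)$ and
$(v_i)$ be regular families with frequencies $\omega_i\to0$ and $\omega'_i\to0$.
Suppose that $u_i\to\lambda h$ and $v_i\to\lambda'h$ pointwise. Then, for every
$U\in\Scal$ and $n_i\to\infty$,
\[
\Eb\big|\Gamma(u_i,v_i)(\xi^U_{n_i})
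-\beta\lambda\lambda'e_{\omega_i+\omega'_i}(\xi^U_{n_i})\big|\to0.
\]
\end{prop}

\begin{proof}
Let $u,v$ range over a regular family that contains $h$ and all $u_i,v_i$. Define
$\Gamma_R(u,v)$ by the right side of \eqref{e-cov}, with $\eta$ and $\eta^y$
replaced by their intersections with $y+B_R$. By \eqref{e-loc},
\[
|\Gamma(u,v)-\Gamma_R(u,v)|
\le C\sum_{y,z:\,|z-y|>R}\pi_y\pi_z\,(\gamma_u+\gamma_v)(z-y).
\]
For $y\ne z$, the mean of $(\pi_y\pi_z)(\xi^U_n)$ is $\Pb(y,z\in\xi^U_{n+1})$.
Thus, by \eqref{e-rho},
\begin{equation}\label{e-trunc}
\sup_n\Eb\big|(\Gamma(u,v)-\Gamma_R(u,v))(\xi^U_n)\big|
\le C_U\|\gamma_u+\gamma_v\|_{>R}.
\end{equation}
The right side tends to $0$ as $R\to\infty$, uniformly in $u$ and $v$.

Now fix $R$. If $u,v$ have frequencies $\omega,\omega'$, then
\[
\Gamma_R(u,v)(W)=\sum_{y\in\Z^d}e^{\ii(\omega+\omega')\cdot y}\,
\Phi\big((\pi_{y+z}(W))_{z\in B_R}\big).
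\]
Here $\Phi$ is a polynomial without constant term, of degree at most $2$ in each
variable. Its coefficients are bilinear in the values of $u$ and $v$ on subsets
of $B_R$. For $x\ne x'$, we have $|\nabla_x\pi_y|\le q(y-x)$ and
$|\nabla_x\nabla_{x'}\pi_y|\le q(y-x)q(y-x')$. The first and second derivatives
of $\Phi$ are bounded on bounded sets, uniformly in $u,v$. It follows that
\[
\Lip(\Gamma_R(u,v))\le C_R,\qquad
\gamma_{\Gamma_R(u,v)}\le C_R\;q*q*\mathbf 1_{B_{2R}}.
\]
So the $\Gamma_R(u_i,v_i)$ form a regular family, and they converge pointwise to
$\lambda\lambda'\Gamma_R(h,h)$. By Proposition~\ref{prop-lln}, the assertion
holds with $\Gamma_R$ in place of $\Gamma$ and
$\beta_R=\langle\Gamma_R(h,h)\rangle$ in place of $\beta$.

We have $\Eb\Gamma_R(h,h)(\xi_n)\to A\beta_R$. Therefore \eqref{e-trunc} shows
that $\beta_R$ has a finite limit $\beta$, and that
$\Eb\Gamma(h,h)(\xi_n)\to A\beta$. The assertion for $\Gamma$ now follows from
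\eqref{e-trunc} by letting $R\to\infty$.

It remains to show that $\beta>0$. For $u=v=h$, the expectation in \eqref{e-cov}
is the second moment of $\Eb[\nabla_yh(\eta)\mid\text{sites before }y]$. For every
$\vep>0$, it is thus at least
$(\Eb\nabla_yh(\eta))^2\ge2\vep\,\Eb\nabla_yh(\eta)-\vep^2$. Since
$\nabla_yh(\eta)$ is independent of $\{y\in\eta\}$, we get
\[
\Eb\Gamma(h,h)(\xi_n)\ge
\kappa\Big(2\vep\,\Eb\sum_{y\in\xi_{n+1}}\nabla_yh(\xi_{n+1})-\vep^2K\Big).
\]
All terms in the sum are non-negative. Take $\delta=A/(2K)$. By \eqref{e-loc}
and $\gamma_h\le Kg$, the terms with $y\in I_\delta(\xi_{n+1})$ are at least
$A/2$. By Lemma~\ref{lem-iso}, the right side has a positive lower limit when
$\vep$ is small.
\end{proof}

We define $V=\beta/A^2$. Then
$X^n_t(f_k)=(\beta n)^{-1}e_{k/a_n}(\xi_{\lfloor nt\rfloor})$.

\subsection{Discussion and notes}

For the contact process, functions such as $h$ and the dual eigenmeasures were
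studied by Swart \cite{Swa09}. Sturm and Swart \cite{SS14} proved their
uniqueness in the subcritical case. Step~2 in the proof of
Theorem~\ref{thm-ratio} adapts the proof of the renewal theorem by Erd\H os,
Feller and Pollard \cite{EFP49}. Proposition~\ref{prop-lln} plays the role of
the replacement lemmas used for hydrodynamic limits. The bound \eqref{e-exp} is
the usual step towards Freedman's inequality \cite{Fre75}, and \eqref{e-cov} is
a standard identity of Efron--Stein type; compare \cite{Cha08}.

\section{The $r$-point functions and the incipient infinite cluster}
\label{sec-mom}

\subsection{Convergence of the $r$-point functions}

\begin{prop}\label{prop-mom}
Fix $U\in\Scal$, $r\ge1$ and $k_1,\dots,k_r\in\R^d$. Let $n_i=n_i(n)$ be integers
with $n_i/n\to t_i\in(0,\infty)$. Then
\[
(\beta n)^{1-r}\,\Eb\prod_{i=1}^re_{k_i/a_n}(\xi^U_{n_i})
\to h(U)\,\hat M^{(r)}_{\vec t}(\vec k).
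\]
\end{prop}

Call a sequence of random variables $Z_n$ \emph{moderate} if
$\Eb|Z_n|^s=O(n^{s-1})$ for every real $s\ge1$. By H\"older's inequality, a
product of $m$ moderate factors has mean $O(n^{m-1})$. We will use the following
refinement:
\begin{equation}\label{e-replace}
\text{if one of the $m$ factors tends to $0$ in $L^1$, then the mean is }
o(n^{m-1}).
\end{equation}
This holds because $(\Eb|Z_n|^m)^2\le\Eb|Z_n|\;\Eb|Z_n|^{2m-1}$.

\begin{proof}[Proof of Proposition~\ref{prop-mom}]
Write $\lambda_l(s)=e^{-(t_l-s)_+\psi(k_l)}$. Apply It\^o's formula to the
product of $r$ of the martingales in (S1), take expectations, divide by $\vep$,
and let $\vep\downarrow0$ using (S2). This gives
$\hat M^{(1)}_t(k)=e^{-t\psi(k)}$ and, for $r\ge2$,
\begin{equation}\label{e-rec}
\hat M^{(r)}_{\vec t}(\vec k)=\sum_{i<i'}\int_0^{t_i\wedge t_{i'}}
\prod_{l=1}^r\lambda_l(s)\;
\N_0\Big(X_s(f_{k_i+k_{i'}})\prod_{l\ne i,i'}X_{s\wedge t_l}(f_{k_l})\Big)\,ds.
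\end{equation}
We derive the same recursion for the cluster, by induction on $r$. The case
$r=1$ is Proposition~\ref{prop-motion}.

Let $r\ge2$ and $\omega_l=k_l/a_n$, and consider the martingales
\[
M^l_j=\Eb[e_{\omega_l}(\xi^U_{n_l})\mid\Fcal_j]
=P^{(n_l-j)_+}e_{\omega_l}(\xi^U_{j\wedge n_l}),
\qquad\Delta^l_j=M^l_{j+1}-M^l_j.
\]
By \eqref{e-mom} and Jensen's inequality, $M^l_j$ and $|\xi^U_j|$ are moderate,
uniformly in $j\le\max_ln_l$. Expanding the increments of the product gives
\begin{equation}\label{e-expand}
\Eb\prod_{l=1}^re_{\omega_l}(\xi^U_{n_l})=\prod_{l=1}^rM^l_0+
\sum_j\ \sum_{I\subset\{1,\dots,r\}:\,|I|\ge2}
\Eb\Big[\prod_{l\in I}\Delta^l_j\prod_{l\notin I}M^l_j\Big].
\end{equation}
The first term is bounded. By \eqref{e-inc}, the conditional mean of
$\prod_{l\in I}|\Delta^l_j|$ given $\Fcal_j$ is at most $C|\xi^U_j|^{|I|/2}$. By
H\"older's inequality, the term indexed by $(j,I)$ is then $O(n^{r-|I|/2-1})$.
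There are $O(n)$ values of $j$, so the sets with $|I|\ge3$ contribute
$O(n^{r-3/2})$, which is negligible.

For $I=\{i,i'\}$, the term vanishes unless $j<n_i\wedge n_{i'}$, and then it
equals
\begin{equation}\label{e-term}
\Eb\Big[\Gamma\big(P^{n_i-j-1}e_{\omega_i},P^{n_{i'}-j-1}e_{\omega_{i'}}\big)
(\xi^U_j)\prod_{l\ne i,i'}M^l_j\Big].
\end{equation}
The first factor is bounded by $C|\xi^U_j|$, so there are $r-1$ moderate factors.
Let $j=\lfloor sn\rfloor$, where $0<s<t_i\wedge t_{i'}$ and
$s\notin\{t_1,\dots,t_r\}$. By Propositions~\ref{prop-motion}
and~\ref{prop-beta}, the first factor differs by $o(1)$ in $L^1$ from
$\beta\lambda_i(s)\lambda_{i'}(s)e_{\omega_i+\omega_{i'}}(\xi^U_j)$. Similarly,
$M^l_j$ differs by $o(1)$ in $L^1$ from
$\lambda_l(s)e_{\omega_l}(\xi^U_{j\wedge n_l})$. This is trivial for $s>t_l$, and
follows from Propositions~\ref{prop-motion} and~\ref{prop-lln} for $s<t_l$.

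By \eqref{e-replace} and the induction hypothesis, \eqref{e-term} multiplied by
$n(\beta n)^{1-r}$ converges to $h(U)$ times the integrand in \eqref{e-rec}. It
is also bounded uniformly in $j$ and $n$. Writing the sum over $j$ in
\eqref{e-expand} as $n$ times an integral over $s$, we conclude by dominated
convergence.
\end{proof}

\subsection{The survival probability and the proof of Theorem~\ref{thm-iic}}

Let $\theta_n(U)=\Pb(\xi^U_n\ne\varnothing)$. We first show that
\begin{equation}\label{e-surv}
\beta n\,\theta_n(U)\to2h(U)\qquad(U\in\Scal).
\end{equation}
Put $Z_n=|\xi^U_n|/(\beta n)$. By Proposition~\ref{prop-mom} and (S3), the
moments of the finite measures $\Eb[\,|\xi^U_n|;Z_n\in dx]$ converge to those of
$4h(U)xe^{-2x}dx$. This measure is determined by its moments, so the convergence
is also weak. Hence, for $\vep>0$,
\begin{equation}\label{e-small}
\beta n\,\Pb(Z_n>\vep)\to2h(U)e^{-2\vep},\qquad
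\lim_n\Eb[\,|\xi^U_n|;Z_n\le\vep]\le2h(U)\vep^2.
\end{equation}
The first limit gives the lower bound in \eqref{e-surv}. For the upper bound,
the Markov property and a union bound give
\begin{equation}\label{e-boot}
\theta_{n+m}(U)\le\Pb(Z_n>\vep)+\theta_m\,\Eb[\,|\xi^U_n|;Z_n\le\vep].
\end{equation}
Take $U=\{0\}$, $m=n$ and $\vep$ small. Then $\theta_{2n}\le C/n+\theta_n/4$ for
large $n$. So $2^l\theta_{2^l}$ is bounded, and by monotonicity so is $n\theta_n$.
Next, apply \eqref{e-boot} to the decomposition
$n=(n-\lfloor\delta n\rfloor)+\lfloor\delta n\rfloor$. By \eqref{e-small},
\[
\limsup_n\beta n\,\theta_n(U)\le\frac{2h(U)}{1-\delta}+\frac{Ch(U)\vep^2}\delta.
\]
Letting $\vep\downarrow0$ and then $\delta\downarrow0$ proves \eqref{e-surv}. In
particular, $n\theta_n\to2A/\beta=2/(AV)$.

Finally, for $E\in\Fcal_m$ and $n\ge m$,
\[
\Pb^\op_n(E)=\frac{\Eb[F_{n-m}(\xi_m);E]}{\bar\tau_n},\qquad
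\Qb^\op_n(E)=\frac{\Eb[\theta_{n-m}(\xi_m);E]}{\theta_n}.
\]
We have $F_{n-m}(U)\le K|U|$ and $\theta_{n-m}(U)\le\theta_{n-m}|U|$. By dominated
convergence, both expressions tend to
\begin{equation}\label{e-iic}
\Pb^\op_\infty(E):=A^{-1}\Eb[h(\xi_m);E].
\end{equation}
Since $Ph=h$, these are consistent probability measures, and they extend to all
events by Kolmogorov's theorem. The cluster is a.s.\ infinite because
$h(\varnothing)=0$. \qed

\section{Convergence on path space}
\label{sec-path}

\subsection{Local equilibrium in every generation}

Fix $k\in\R^d$ and $T>0$. Put $N=\lceil Tn\rceil$, $\omega=k/a_n$ and
\[
M_j=P^{N-j}e_\omega(\xi_j),\qquad\lambda_j=e^{-(N-j)\psi(k)/n}
\qquad(0\le j\le N).
\]
The following theorem compares the cluster with the martingale $M$ at all times
simultaneously. The error probability is small even in comparison with the
survival probability.

\begin{theorem}\label{thm-all}
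For every $\vep>0$,
\[
\lim_{n\to\infty}n\,\Pb\Big(\max_{j\le N}|M_j-\lambda_je_\omega(\xi_j)|>3\vep n\Big)=0.
\]
\end{theorem}

\begin{proof}
Fix $R>3$, and let $\zeta=\inf\{j:|\xi_j|>Rn\}$. Put
\[
m=\Big\lfloor\frac{\vep^2}{96K^2pR}\cdot\frac n{\log n}\Big\rfloor,\qquad
j'=(j-2m)_+.
\]

\emph{Step 1: fluctuations during $2m$ steps.} Let $j\le J\le N$ and
$Y_l=P^{J-l}e_\omega(\xi_l)$. Iterating \eqref{e-exp} gives, for $|s|\le1/K$,
\[
\Eb\exp\Big(s\operatorname{Re}(Y_j-Y_{j'})-s^2K^2p\sum_{l=j'}^{j-1}|\xi_l|\Big)\le1,
\]
and likewise for the imaginary part. On $\{j\le\zeta\}$, the sum is at most
$2mRn$. We take $s=\pm\vep/(8K^2pRm)$, which is allowed for large $n$, and
obtain
\[
\Pb\big(j\le\zeta,\ |Y_j-Y_{j'}|>\vep n\big)
\le4\exp\Big(-\frac{\vep^2n}{32K^2pRm}\Big)\le4n^{-3}.
\]
Use this with $J=N$ and with $J=j$, and sum over $j$. Outside an event of
probability $O(n^{-2})$, we then have, for all $j\le N\wedge\zeta$,
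\begin{equation}\label{e-conc}
|M_j-M_{j'}|\le\vep n,\qquad
|e_\omega(\xi_j)-P^{j-j'}e_\omega(\xi_{j'})|\le\vep n.
\end{equation}

\emph{Step 2: relaxation during $2m$ steps.} We claim that
\begin{equation}\label{e-relax}
\max_{j\le N\wedge\zeta}\big|M_{j'}-\lambda_jP^{j-j'}e_\omega(\xi_{j'})\big|=o(n),
\end{equation}
with a deterministic bound. If $j<2m$, then $j'=0$ and the difference is at most
$2K$ in modulus. If $j\ge2m$, then the difference equals $P^mw_{n,j}(\xi_{j'})$,
where
\[
w_{n,j}=P^{N-j+m}e_\omega-\lambda_jP^me_\omega.
\]
These functions form a regular family. Since $m\to\infty$ and $m/n\to0$,
Proposition~\ref{prop-motion} shows that $w_{n,j}\to0$ pointwise along every
sequence for which $n\to\infty$ and $j/n$ converges. Hence
$\max_{j\le N}|w_{n,j}(U)|\to0$ for each $U$. We list the $w_{n,j}$ as a single
sequence and apply Lemma~\ref{lem-unif}. This gives $\vep_n\to0$ such that
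\[
|P^mw_{n,j}(U)|\le\vep_nRn\big(1+Rn\sqrt{b_m}\big)
\qquad\text{for all }j\le N\text{ and }|U|\le Rn.
\]
By (T2), $n\sqrt{b_m}\le Cn/(m\log m)$ is bounded. Also $|\xi_{j'}|\le Rn$,
because $j'<\zeta$. This proves \eqref{e-relax}. Since $\lambda_j\le1$,
\eqref{e-conc} and \eqref{e-relax} together give
\begin{equation}\label{e-stopped}
\Pb\Big(\max_{j\le N\wedge\zeta}|M_j-\lambda_je_\omega(\xi_j)|>3\vep n\Big)=O(n^{-2}).
\end{equation}

\emph{Step 3: removal of the stopping time.} Apply \eqref{e-stopped} with $k=0$
and $\vep=1$. If $\zeta\le N$ and the event in \eqref{e-stopped} does not occur,
then $F_{N-\zeta}(\xi_\zeta)\ge(R-3)n$. Now $F_{N-j}(\xi_j)$ is a non-negative
martingale with mean at most $K$. By Doob's inequality,
\[
\limsup_nn\,\Pb(\zeta\le N)\le\frac K{R-3}.
\]
We combine this with \eqref{e-stopped} for the given $k$ and $\vep$, and let
$R\to\infty$.
\end{proof}

For a complex-valued path $y$, let
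$\operatorname{osc}(y,\delta)=\sup\{|y_s-y_t|:s,t\le T,\ |s-t|\le\delta\}$.

\begin{prop}\label{prop-osc}
For every $\vep>0$,
\[
\lim_{\delta\downarrow0}\limsup_{n\to\infty}
n\,\Pb\big(\operatorname{osc}(X^n(f_k),\delta)>\vep\big)=0.
\]
\end{prop}

\begin{proof}
By Theorem~\ref{thm-all}, we may replace $X^n_{j/n}(f_k)$ by
$Y_j=M_j/(\beta n\lambda_j)$. By \eqref{e-burk} and \eqref{e-mom}, we have
$\Eb|M_j-M_i|^4\le C(j-i)^2n$ and $\Eb|M_j|^4\le Cn^3$. Also
$|\lambda_j^{-1}-\lambda_i^{-1}|\le C|j-i|/n$. Therefore
\[
n\,\Eb|Y_j-Y_i|^4\le C\Big(\frac{j-i}n\Big)^2.
\]
Let $H_l$ be the maximum of $|Y_{(a+1)2^l}-Y_{a2^l}|$ over the integers $a\ge0$
with $(a+1)2^l\le N$. Summing over $a$ gives $n\Eb H_l^4\le C2^l/n$. By dyadic
decomposition of intervals,
\[
\max_{|i-j|\le2\delta n}|Y_j-Y_i|\le2\sum_{l:\,2^l\le2\delta n}H_l.
\]
By Minkowski's inequality, the fourth moment of the right side is at most
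$C\delta/n$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

Fix $t>0$. We first prove that
\begin{equation}\label{e-sb}
\text{under }\Pb^\op_{\lfloor nt\rfloor},\text{ the law of $X^n$ converges weakly
on $\mathcal D$ to }\Pb_t.
\end{equation}

\emph{Finite-dimensional distributions.} We apply Proposition~\ref{prop-mom} with
one extra factor $|\xi_{\lfloor nt\rfloor}|$. It shows that all joint moments of
the variables $X^n_s(f_k)$, with $s>0$ and $k\in\R^d$, converge to those under
$\Pb_t$. This includes complex conjugates, since $\bar f_k=f_{-k}$. By (S3) and
the Cauchy--Schwarz inequality, $X_s(1)$ has an exponential moment under
$\Pb_t$. As $|X_s(f_k)|\le X_s(1)$, the method of moments gives joint convergence
in law of any finite number of these variables.

The Fourier transform of the mean measure of $X^n_s$ converges to a continuous
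function. So the mean measures are tight, and hence so are the laws of $X^n_s$
on $\mathcal M$. Since Fourier transforms determine measures, the
$\mathcal M$-valued finite-dimensional distributions converge. At time $0$ we
have $X^n_0\to0=X_0$.

\emph{Oscillations.} We equip $\mathcal M$ with the metric
\[
\mathsf d(\mu,\nu)=|\mu(1)-\nu(1)|\wedge1
+\int_{\R^d}\big(|\mu(f_k)-\nu(f_k)|\wedge1\big)e^{-|k|^2}dk.
\]
It induces the weak topology. Indeed, if $\mathsf d(\mu_n,\mu)\to0$, then the
total masses converge. By Fourier inversion and dominated convergence, so do the
integrals of Schwartz functions, and weak convergence follows. The converse is
clear. The Skorokhod topology does not depend on the choice of a compatible
metric \cite{Jak86}.

By the Cauchy--Schwarz inequality and \eqref{e-mom},
$\Pb^\op_{\lfloor nt\rfloor}(E)\le C\sqrt{n\Pb(E)}$ for every event $E$. So
Proposition~\ref{prop-osc} gives, for all $k$ and $T$,
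\[
\lim_{\delta\downarrow0}\limsup_n\Eb^\op_{\lfloor nt\rfloor}
\big[\operatorname{osc}(X^n(f_k),\delta)\wedge1\big]=0.
\]
We integrate over $k$, using the reverse Fatou lemma and dominated convergence,
to get
\[
\lim_{\delta\downarrow0}\limsup_n\Eb^\op_{\lfloor nt\rfloor}
\Big[\sup_{s,s'\le T,\ |s-s'|\le\delta}\mathsf d(X^n_s,X^n_{s'})\Big]=0.
\]
Thus, on $[0,T]$, the process $X^n$ is uniformly close in probability to the
step process $s\mapsto X^n_{\delta\lfloor s/\delta\rfloor}$. The latter converges
in law to the corresponding step process of $X$, which tends to $X$ as
$\delta\downarrow0$ by continuity. Now \eqref{e-sb} follows from
\cite[Theorem 3.2]{Bil99}.

\emph{Proof of (a).} By \eqref{e-iic}, the total variation distance between
$\Pb^\op_\infty$ and $\Pb^\op_m$ on $\Fcal_m$ is at most
\begin{equation}\label{e-tv}
\Eb\Big|\frac{h(\xi_m)}A-\frac{|\xi_m|}{\bar\tau_m}\Big|.
\end{equation}
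This tends to $0$ by Proposition~\ref{prop-lln}, since $\langle h\rangle=1$. Also
$\Pb_\infty=\Pb_t$ up to time $t$. By \eqref{e-sb}, the processes stopped at time
$t$ therefore converge in law. Since $t$ is arbitrary, (a) follows.

\emph{Proof of (b).} The density of $\Qb^\op_{\lfloor nt\rfloor}$ with respect to
$\Pb^\op_{\lfloor nt\rfloor}$ is $c_n/X^n_t(1)$, where
$c_n=\bar\tau_{\lfloor nt\rfloor}/(\beta n\theta_{\lfloor nt\rfloor})\to t/2$. By
\eqref{e-sb}, these densities converge in law, jointly with $X^n$, to
$t/(2X_t(1))$. By (S3), this limit is the density of
$\N_0(\,\cdot\mid X_t(1)>0)$ with respect to $\Pb_t$. The densities and their
limit are non-negative and have mean $1$, so the densities are uniformly
integrable. This proves (b).

\emph{Proof of (c).} The first limit is Proposition~\ref{prop-mom} with
$U=\{0\}$, since $AV=\beta/A$. For the second, take $t\ge\max_it_i$. We have
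already proved the limit with $\Pb^\op_{\lfloor nt\rfloor}$ in place of
$\Pb^\op_\infty$. The difference of the two densities in \eqref{e-tv}, with
$m=\lfloor nt\rfloor$, is moderate and tends to $0$ in $L^1$. Now apply
\eqref{e-replace} with $r+1$ factors. \qed

\subsection{The largest generation}

\begin{proof}[Proof of Corollary~\ref{cor-width}]
The total mass of the super-process is a continuous non-negative martingale that
is eventually $0$. By (S3) and optional stopping, for every $x>0$,
\[
\N_0\big(\sup_tX_t(1)\ge x\big)
=\lim_{\delta\downarrow0}\N_0\Big(\frac{X_\delta(1)}x\wedge1\Big)=\frac1x.
\]
By continuity in $x$, the same formula holds with a strict inequality.

The event in the corollary is $\{\sup_tX^n_t(1)>1/\beta\}$. Let
$0<\delta<T$. By \eqref{e-surv}, Theorem~\ref{thm-main}(b) with $t=\delta$ and
the portmanteau theorem, all limit points of
$n\Pb(\sup_{\delta\le t\le T}X^n_t(1)>1/\beta)$ lie between
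\[
\frac A\beta\,\N_0\Big(\sup_{\delta\le t\le T}X_t(1)>\frac1\beta\Big)
\qquad\text{and}\qquad
\frac A\beta\,\N_0\Big(\sup_tX_t(1)\ge\frac1\beta\Big)=A.
\]
The first of these tends to $A$ as $\delta\downarrow0$ and $T\to\infty$. The
times after $T$ contribute at most $n\theta_{\lfloor nT\rfloor}\le C/T$. For the
times before $\delta$, we use Theorem~\ref{thm-all} with $k=0$ and horizon
$\delta$, followed by Doob's inequality. This gives
\[
n\,\Pb\big(\max_{j\le\delta n}|\xi_j|>n\big)
\le o(1)+\frac4n\,\Eb|\xi_{\lceil\delta n\rceil}|^2\le o(1)+C\delta.
\]
Let $\delta\downarrow0$ and $T\to\infty$.
\end{proof}

\subsection{Discussion and notes for Sections~\ref{sec-mom}--\ref{sec-path}}

Martingale proofs of convergence of interacting particle systems to SBM go back
to \cite{DP99}, for contact processes whose range grows with the scaling, and to
\cite{CDP00}, for the voter model. In our setting the range is fixed and the
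interaction does not vanish in the limit. It is absorbed into $h$ and $\beta$.

That the $r$-point functions determine the asymptotics of the survival
probability is an idea of van der Hofstad and Holmes \cite{HH13}. They use an
induction over scales from Kozma and Nachmias \cite{KN09}, and \eqref{e-boot} is
a version of their argument. Fourier test functions and fourth moments are also
used in the tightness criterion of \cite{HHP17}. That criterion asks for a bound
on the increments of the process itself. Theorem~\ref{thm-all} lets us estimate
the increments of a martingale instead.

We have not treated the contact process, or the historical process that records
the ancestral paths. It would be interesting to extend the method to both, and
to know whether (T2) can be weakened to $\sum_nnb_n<\infty$. The only place where
we use more than this is Step~2 in the proof of Theorem~\ref{thm-all}.

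\begin{thebibliography}{99}
\small

\bibitem{Bil99} P.~Billingsley. \emph{Convergence of Probability Measures}, 2nd
edition. Wiley, 1999.

\bibitem{BH26} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and the
$k$-point function for high-dimensional percolation. arXiv:2607.22387, 2026.

\bibitem{CCFK26} M.~Cabezas, D.~Croydon, A.~Fribergh and N.~Kawamoto. Range
convergence and sharp one-arm asymptotics for the critical percolation cluster
in high dimensions. arXiv:2607.24561, 2026.

\bibitem{CCHS25} Shirshendu Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe. Robust
construction of the incipient infinite cluster in high dimensional critical
percolation. Preprint, 2025.

\bibitem{CCHS26} Shirshendu Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe.
Convergence of $k$-point functions in high dimensional percolation.
arXiv:2604.08462, 2026.

\bibitem{Cha08} Sourav Chatterjee. A new method of normal approximation.
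\emph{Ann. Probab.} \textbf{36}, 2008.

\bibitem{CHK} L.-C.~Chen, S.~Handa and Y.~Kamijima. Mean-field behavior of
nearest-neighbor oriented percolation on the BCC lattice above $8+1$ dimensions.
arXiv:2106.14211.

\bibitem{CS08} L.-C.~Chen and A.~Sakai. Critical behavior and the limit
distribution for long-range oriented percolation.~I. \emph{Probab. Theory Related
Fields} \textbf{142}:151--188, 2008.

\bibitem{CS09} L.-C.~Chen and A.~Sakai. Critical behavior and the limit
distribution for long-range oriented percolation.~II: Spatial correlation.
\emph{Probab. Theory Related Fields} \textbf{145}:435--458, 2009.

\bibitem{CDP00} J.T.~Cox, R.~Durrett and E.~Perkins. Rescaled voter models
converge to super-Brownian motion. \emph{Ann. Probab.} \textbf{28}, 2000.

\bibitem{DP99} R.~Durrett and E.~Perkins. Rescaled contact processes converge to
super-Brownian motion in two or more dimensions. \emph{Probab. Theory Related
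Fields} \textbf{114}, 1999.

\bibitem{EFP49} P.~Erd\H os, W.~Feller and H.~Pollard. A property of power series
with positive coefficients. \emph{Bull. Amer. Math. Soc.} \textbf{55}, 1949.

\bibitem{Fre75} D.~Freedman. On tail probabilities for martingales.
\emph{Ann. Probab.} \textbf{3}, 1975.

\bibitem{H06} R.~van der Hofstad. Infinite canonical super-Brownian motion and
scaling limits. \emph{Comm. Math. Phys.} \textbf{265}, 2006. arXiv:math/0405328.

\bibitem{HHS02} R.~van der Hofstad, F.~den Hollander and G.~Slade. Construction
of the incipient infinite cluster for spread-out oriented percolation above
$4+1$ dimensions. \emph{Comm. Math. Phys.} \textbf{231}, 2002.

\bibitem{HHS07} R.~van der Hofstad, F.~den Hollander and G.~Slade. The survival
probability for critical spread-out oriented percolation above $4+1$ dimensions.
I.~Induction, \emph{Probab. Theory Related Fields} \textbf{138}:363--389, 2007;
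II.~Expansion, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{43}, 2007.

\bibitem{HH13} R.~van der Hofstad and M.~Holmes. The survival probability and
$r$-point functions in high dimensions. \emph{Ann. of Math.} \textbf{178}, 2013.

\bibitem{HHP17} R.~van der Hofstad, M.~Holmes and E.~Perkins. A criterion for
convergence to super-Brownian motion on path space. \emph{Ann. Probab.}
\textbf{45}, 2017.

\bibitem{HS02} R.~van der Hofstad and G.~Slade. A generalised inductive approach
to the lace expansion. \emph{Probab. Theory Related Fields} \textbf{122}, 2002.

\bibitem{HS03} R.~van der Hofstad and G.~Slade. Convergence of critical oriented
percolation to super-Brownian motion above $4+1$ dimensions. \emph{Ann. Inst. H.
Poincar\'e Probab. Statist.} \textbf{39}, 2003.

\bibitem{HP07} M.~Holmes and E.~Perkins. Weak convergence of measure-valued
processes and $r$-point functions. \emph{Ann. Probab.} \textbf{35}, 2007.

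\bibitem{HP20} M.~Holmes and E.~Perkins. On the range of lattice models in high
dimensions. \emph{Probab. Theory Related Fields} \textbf{176}, 2020.

\bibitem{Hut25} T.~Hutchcroft. Critical long-range percolation I: High effective
dimension. Preprint, 2025.

\bibitem{Jak86} A.~Jakubowski. On the Skorokhod topology. \emph{Ann. Inst. H.
Poincar\'e Probab. Statist.} \textbf{22}, 1986.

\bibitem{KN09} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds
in high dimensions. \emph{Invent. Math.} \textbf{178}, 2009.

\bibitem{NY93} B.G.~Nguyen and W.-S.~Yang. Triangle condition for oriented
percolation in high dimensions. \emph{Ann. Probab.} \textbf{21}:1809--1844, 1993.

\bibitem{NY95} B.G.~Nguyen and W.-S.~Yang. Gaussian limit for critical oriented
percolation in high dimensions. \emph{J. Stat. Phys.} \textbf{78}:841--876, 1995.

\bibitem{Per02} E.~Perkins. Dawson--Watanabe superprocesses and measure-valued
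diffusions. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour,
1999)}, Lecture Notes in Math. \textbf{1781}. Springer, 2002.

\bibitem{SS14} A.~Sturm and J.M.~Swart. Subcritical contact processes seen from
a typical infected site. \emph{Electron. J. Probab.} \textbf{19}, 2014.

\bibitem{Swa09} J.M.~Swart. The contact process seen from a typical infected
site. \emph{J. Theoret. Probab.} \textbf{22}, 2009.

\end{thebibliography}
\end{document}
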